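\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.54cm]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\El}{\mathrm{L}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
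\newcommand{\ba}{\mathbf{a}}
\newcommand{\dom}{\mathsf{D}}
\newcommand{\ran}{\mathsf{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title[Kato's problem with arbitrary lower-order terms]{The Kato square root problem and boundary value problems for Schr\"odinger equations with arbitrary lower-order terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Kato square root problem for all sectorial second-order systems that have a bounded principal symbol and satisfy G\aa rding's inequality. The lower-order coefficients may be distributions, and they enter the estimates only through the angle of sectoriality and the G\aa rding constant. For scalar Schr\"odinger operators $-\Delta+V$ we also dispense with G\aa rding's inequality: the square root estimate holds whenever the form is closable and sectorial, with constants that depend only on the angle. This fails for a magnetic Schr\"odinger operator with smooth coefficients in the plane. As an application, we solve the $\El^2$-Regularity and Neumann problems in the upper half-space for transversally independent block or Hermitian systems with electric and magnetic potentials, without reverse H\"older or smallness conditions.
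\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study second-order operators
\begin{equation}\label{eq:L}
L=-\sum_{j,k=1}^n\partial_jA_{jk}\partial_k+\sum_{j=1}^n b_j\partial_j+V
\end{equation}
acting on $\C^N$-valued functions on an open set $\Omega\subseteq\R^n$. When $L$ is defined by a closed sectorial form, the square root problem of Kato~\cite{Kato} asks whether the domain of $L^{1/2}$ is the domain of the form. McIntosh~\cite{Mc} showed that this can fail for abstract forms. For bounded elliptic coefficients $A$ on $\R^n$, it was proved by Auscher--Hofmann--Lacey--McIntosh--Tchamitchian~\cite{AHLMT} (see~\cite{AHMT,AKM} for systems). That theorem underlies the solvability of boundary value problems with transversally independent coefficients in~\cite{AAM2,AE}.

Unbounded lower-order terms have been treated one class at a time. Gesztesy--Hofmann--Nichols~\cite{GHN} allowed coefficients in suitable spaces $\El^p+\El^\infty$. Bailey~\cite{Bailey} allowed potentials with values in a sector, subject to a regularity estimate for a power of $-\Delta+|V|$ larger than $\frac12$. Escauriaza--Hofmann~\cite{EH} allowed real divergence-free drifts that come from a skew-symmetric matrix in BMO. Morris--Turner~\cite{MT} obtained quadratic estimates and $\El^2$-solvability for potentials in the reverse H\"older class $\mathrm{RH}^q$ with $q\geq\max\{\frac n2,2\}$. The $\El^p$-theory of Dumont--Morris~\cite{DM}, which was the starting point for this paper, is built on those estimates and inherits their hypothesis. Bortz--Hofmann--Luna Garc\'ia--Mayboroda--Poggi~\cite{BHLMP} solved boundary value problems with electric and magnetic potentials that are small in critical Lebesgue spaces. Mixed and Robin boundary conditions were treated by Bechtel--Egert--Haller-Dintelmann~\cite{BEH} and Bechtel--Ros\'en~\cite{BR}. A result for Dirichlet conditions on arbitrary domains with general potentials was announced in the preprint~\cite{BO}, which we do not use.

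Our aim is to make no structural assumption on the lower-order terms at all. We therefore state the hypotheses in terms of a sesquilinear form $\h$ on $\El^2:=\El^2(\Omega;\C^N)$ with domain $\cV$. We let $\h_0:=\frac12(\h+\h^*)$ denote its real part and write $\h_0(u):=\h_0(u,u)$.
\begin{enumerate}[label=(H\arabic*)]
\item The form $\h$ is densely defined and closed, and $|\Im\h(u,u)|\leq M\h_0(u)$ for some $M>0$ and all $u\in\cV$.
\item There is $\Lambda>0$ such that for all $\eta\in\R+C_c^\infty(\R^n;\R)$ we have $\eta\cV\subseteq\cV$ and
\[
|\h(\eta^2u,v)-2\h(\eta u,\eta v)+\h(u,\eta^2v)|\leq\Lambda\int_\Omega|\nabla\eta|^2|u||v|\qquad\text{for all }u,v\in\cV.
\]
\item There are $\lambda>0$, an open set $O\supseteq\Omega$ and Hermitian matrices $\ba_1,\dots,\ba_n\in\El^2_\loc(O;\C^{N\times N})$ such that each $u\in\cV$ is the restriction of some $\tilde u\in\mathrm{W}^{1,2}_{\ba,0}(O)$ with $\lambda\|\nabla_\ba\tilde u\|_2^2\leq\h_0(u)$.
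\end{enumerate}
Here $\nabla_\ba:=\nabla-i\ba$, and $\mathrm{W}^{1,2}_{\ba,0}(O)$ is the closure of $C_c^\infty(O;\C^N)$ in its graph norm.

Condition (H1) is what is needed to pose the problem. Condition (H2) says that $\h$ has order at most two and a bounded principal symbol. It does not see $b$, $V$ or the skew-symmetric part of $A$, all of which may be distributions (see Remark~\ref{rem:H2}). Condition (H3) with $O=\Omega$ and $\ba=0$ is G\aa rding's inequality for Dirichlet conditions. The choice $O=\R^n$ allows for Neumann, Robin and mixed conditions when Sobolev extension is available.

\begin{thm}\label{thm:main}
If $\h$ satisfies \textup{(H1)}, \textup{(H2)} and \textup{(H3)}, then the associated operator $L$ satisfies
\begin{equation}\label{eq:Kato}
\dom(L^{1/2})=\cV\quad\text{and}\quad\|L^{1/2}u\|_2^2\eqsim\Re\h(u,u)\quad\text{for all }u\in\cV.
\end{equation}
The implicit constants depend only on $n$, $N$, $M$, $\Lambda$ and $\lambda$.
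\end{thm}

The real part of the potential may oscillate so much that neither its positive nor its negative part is controlled by the form. In particular, we cannot start from a factorisation $\h(u,v)=\langle BGu,Gv\rangle$ with a local operator $G$ and a bounded multiplier $B$, or even from a non-negative energy density.

For scalar Schr\"odinger operators, a different argument removes (H3) as well. This includes critical potentials, for which the form does not control the gradient.

\begin{thm}\label{thm:Schr}
Let $\Omega\subseteq\R^n$ be open and let $V$ be a complex distribution on $\Omega$. Suppose that the form $\h(u,v):=\langle\nabla u,\nabla v\rangle+V(u\bar v)$ on $C_c^\infty(\Omega)$ is closable and that $|\Im\h(u,u)|\leq M\Re\h(u,u)$ for some $M>0$. Then its closure satisfies~\eqref{eq:Kato}, with constants that depend only on $M$.
\end{thm}

Closability is automatic when $V\in\El^2_\loc(\Omega)$, in which case $L$ is the Friedrichs extension. Adding a constant to $L$ changes neither of the domains in~\eqref{eq:Kato}, so both theorems also identify $\dom(L^{1/2})$ for accretive operators that satisfy their hypotheses after a shift. The next result shows that (H3) cannot be omitted from Theorem~\ref{thm:main}, and that first-order terms cannot be added to Theorem~\ref{thm:Schr}.

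\begin{thm}\label{thm:counter}
There are $\ba\in C^\infty(\R^2;\R^2)$ and $V\in C^\infty(\R^2;\C)$ such that $-(\nabla-i\ba)^2+V$ is sectorial on $C_c^\infty(\R^2)$ with $M=1$, but the form domain of its Friedrichs extension $L$ is not contained in $\dom(L^{1/2})$.
\end{thm}

We now turn to boundary value problems in $\R^{1+n}_+$ with $n\geq3$. Let $\ba_1,\dots,\ba_n,\mu\in\El^2_\loc(\R^n;\C^{N\times N})$, with each $\ba_j$ Hermitian, and set
\[
\nabla_\mu u:=(\nabla_\ba u,\mu u),\qquad\nabla_{t,\mu}u:=(\partial_tu,\nabla_\mu u).
\]
We label the two components of such vectors by $\perp$ and $\parallel$. The completion $\dot\cV^{1,2}$ of $C_c^\infty(\R^n;\C^N)$ in the norm $\|\nabla_\mu\cdot\|_2$ is a subspace of $\El^{2n/(n-2)}$, by the diamagnetic and Sobolev inequalities. Let $\cA=\cA(x)$ be a bounded measurable matrix such that, for some $\lambda>0$,
\begin{equation}\label{eq:ell}
\Re\langle\cA(f,\nabla_\mu g),(f,\nabla_\mu g)\rangle\geq\lambda(\|f\|_2^2+\|\nabla_\mu g\|_2^2)\qquad\text{for all }f,g\in C_c^\infty(\R^n;\C^N).
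\end{equation}
It is called \emph{block} if $\cA_{\perp\parallel}=0$ and $\cA_{\parallel\perp}=0$. By an \emph{admissible solution} we mean $u\in\El^2_\loc((0,\infty);\dot\cV^{1,2})$ such that
\[
\sup_{t>0}\frac1t\int_t^{2t}\|\nabla_{t,\mu}u(s)\|_2^2\dd s<\infty
\quad\text{and}\quad
\iint\cA\nabla_{t,\mu}u\cdot\overline{\nabla_{t,\mu}\varphi}=0\text{ for all }\varphi\in C_c^\infty(\R^{1+n}_+;\C^N).
\]
Its conormal derivative is $\partial_\nu u:=(\cA\nabla_{t,\mu}u)_\perp$. We let $\mathcal N_rF(x)$ denote the supremum over $t>0$ of the $\El^r$-averages of $F$ on the Whitney boxes $(\frac t2,2t)\times B(x,t)$.

\begin{thm}\label{thm:BVP}
Suppose that $\cA$ satisfies~\eqref{eq:ell} and is block or Hermitian, and let $r\in[1,2)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $h\in\El^2$ there is a unique admissible solution with $\partial_\nu u(t)\to h$ in $\El^2$ as $t\to0$.
\item For each $g\in\dot\cV^{1,2}$ there is a unique admissible solution with $\nabla_\mu u(t)\to h:=\nabla_\mu g$ in $\El^2$ as $t\to0$.
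\end{enumerate}
In both cases the convergence also holds almost everywhere for $\El^r$-Whitney averages, and
\[
\|\mathcal N_r(\nabla_{t,\mu}u)\|_2^2\eqsim\int_0^\infty\|t\partial_t\nabla_{t,\mu}u\|_2^2\frac{\dd t}{t}\eqsim\|h\|_2^2,
\]
with constants that depend only on $n$, $N$, $r$, $\lambda$ and $\|\cA\|_\infty$.
\end{thm}

The equations in~\cite{MT,DM} correspond to $\ba=0$ and $\mu=V^{1/2}$. Those papers take $r=2$. We take $r<2$ because the maximal function of $|\mu|^2$ need not be locally integrable, and we do not consider data in $\El^p$ for $p\neq2$. The theorem also applies to
\[
-(\partial_t-ia_0)^2u-(\nabla-i\ba)^2u+Vu=0
\]
with $0\leq V\in\El^1_\loc(\R^n)$ and real $a_0\in\El^n(\R^n)$ of any size, in contrast with~\cite{BHLMP}. Indeed, the choice $\mu=(V+a_0^2)^{1/2}$ gives a bounded Hermitian $\cA$, and~\eqref{eq:ell} holds because $\|a_0g\|_2\lesssim\|a_0\|_n\|\nabla_\ba g\|_2$.

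Let us describe the proof of Theorem~\ref{thm:main}. As in~\cite{AHLMT}, we test a square function on approximate local solutions, but there is no stopping time argument. G\aa rding's inequality is used only to prove a version of Dorronsoro's inequality~\cite{Dor}, in which the affine functions on a cube are replaced by some space of bounded dimension. The missing energy density is replaced by local energies, which are constructed by shorting a form as in~\cite{AT}. The approximate solutions for $\h$ and for $\h_0$ then give two filtrations that are finite-dimensional up to square summable errors. We extend the matrix-weighted Carleson embedding theorem of Culiuc--Treil~\cite{CT} to such filtrations. Applying it alternately to the two filtrations, and using the Cayley--Hamilton theorem, we transfer estimates from one to the other.

Section~\ref{sec:pre} contains the Caccioppoli and Dorronsoro inequalities, and Section~\ref{sec:Car} contains the embedding theorems. The four theorems above are proved in order in Sections~\ref{sec:main}--\ref{sec:BVP}. Sections~\ref{sec:Schr} and~\ref{sec:counter} depend only on Section~\ref{sec:pre}.

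\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
Functions on $\Omega$ are extended by zero, and $\|u\|_E:=\|u\|_{\El^2(E)}$. Cubes are open with sides parallel to the axes, $\ell(Q)$ is the sidelength of $Q$, and $cQ$ is its concentric dilate. The family $\cD(Q_0)$ consists of $Q_0$ and the cubes obtained from it by repeated division into $3^n$ equal \emph{children}. A \emph{seminorm} always means the square root of a non-negative quadratic form.

\subsection{Sectorial forms}
Suppose that $\h$ satisfies (H1). We use the following facts from~\cite[Chapter~VI]{KatoBook}: $|\h(u,v)|\leq(1+M)\h_0(u)^{1/2}\h_0(v)^{1/2}$, the operator $L$ is maximal accretive, $L^*$ is associated with $\h^*$, and $\dom(L)$ is dense in $\cV$. For $u\in\El^2$ and $t>0$, set
\[
u_t:=(1+t^2L)^{-1}u,\qquad\cI_L(u):=\int_0^\infty\|u-u_t\|_2^2\frac{\dd t}{t^3}.
\]
Maximal accretive operators satisfy quadratic estimates on the closure of their range (see~\cite[Chapter~7]{Haase}). Applied to $L^{1/2}u$, these give
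\begin{equation}\label{eq:QE}
\cI_L(u)\eqsim\|L^{1/2}u\|_2^2\eqsim\int_0^\infty\|Le^{-tL}u\|_2^2\dd t\qquad\text{for all }u\in\dom(L^{1/2}),
\end{equation}
with constants that depend only on $M$. If $u^k\to u$ and $(1+t^2L_k)^{-1}u^k\to u_t$ weakly for each $t>0$, then Fatou's lemma gives
\begin{equation}\label{eq:lsc}
\cI_L(u)\leq\liminf_{k\to\infty}\cI_{L_k}(u^k).
\end{equation}

\begin{lem}\label{lem:crit}
If $\cI_L(u)+\cI_{L^*}(u)\lesssim\h_0(u)$ for all $u$ in a dense subspace of $\cV$, then~\eqref{eq:Kato} holds.
\end{lem}
\begin{proof}
The bound extends to $\cV$ by~\eqref{eq:lsc}. By~\eqref{eq:QE} and the density of $\dom(L)$ and $\dom(L^*)$ in $\cV$, both square roots are defined on $\cV$ and bounded by a multiple of $\h_0^{1/2}$. For $u\in\dom(L)$ we then have $\h_0(u)\leq|\langle L^{1/2}u,(L^*)^{1/2}u\rangle|\lesssim\|L^{1/2}u\|_2\h_0(u)^{1/2}$. The result follows because $\dom(L)$ is a core for $L^{1/2}$.
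\end{proof}

\subsection{Locality and Caccioppoli's inequality}
Let $\cV_Q$ be the closure in $\cV$ of the functions in $\cV$ that vanish outside a compact subset of $Q$. Under (H2), it is dense in $\El^2(Q\cap\Omega)$. Note that (H1) and (H2) pass to $\h^*$ and $\h_0$. Item (iii) below shows that sectoriality alone controls the first-order terms. Its proof uses the exponential conjugation familiar from Davies' method.

\begin{lem}\label{lem:Cacc}
Suppose that \textup{(H1)} and \textup{(H2)} hold. Let $u\in\cV$ and $\eta\in C_c^\infty(\R^n;[-1,1])$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u=0$ on $Q$ and $\phi\in\cV_Q$, then $\h(u,\phi)=\h(\phi,u)=0$.
\item We have $\h_0(\eta u)\leq2\h_0(u)+\Lambda\||\nabla\eta|u\|_2^2$.
\item If $\eta\geq0$, then $\h_0(\eta u)\leq2\Re\h(u,\eta^2u)+C\||\nabla\eta|u\|_2^2$, where $C=C(M,\Lambda)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), we may assume that $\phi$ has compact support in $Q$. We then apply (H2) with a function in $C_c^\infty(Q)$ that equals $1$ near this support. For (ii), we add the inequalities (H2) for $\eta$ and $\zeta:=(2-\eta^2)^{1/2}$, with $v=u$, and use $\h_0(\zeta u)\geq0$ and $|\nabla\zeta|\leq|\nabla\eta|$.

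It suffices to prove (iii) with $\eta$ replaced by $\eta+c$ for $c>0$, so we may assume that $\psi:=\log\eta\in\R+C_c^\infty$. Multiplication by $\psi$ is bounded on $\cV$ by (ii). Hence, with $v:=\eta u$, the function $k(z):=\h(e^{z\psi}v,e^{-\bar z\psi}v)$ is entire. By (H2), we have $|k''(z)|\leq X:=\Lambda\||\nabla\eta|u\|_2^2$ for all $z\in\C$. For $\tau>0$, the numbers $k(\pm i\tau)$ are diagonal values of $\h$, so (H1) and Taylor's formula give
\[
2\tau|k'(0)|-\tau^2X\leq|k(i\tau)|+|k(-i\tau)|\leq(1+M)\Re\big(k(i\tau)+k(-i\tau)\big)\leq(1+M)(2\h_0(v)+\tau^2X).
\]
The choice $\tau=2(1+M)$ yields $|k'(0)|\leq\frac12\h_0(v)+CX$. Finally, $\Re\h(u,\eta^2u)=\Re k(-1)\geq\h_0(v)-|k'(0)|-X$.
\end{proof}

\begin{rem}\label{rem:H2}
Let $\h$ be the form of~\eqref{eq:L} on $C_c^\infty(\Omega;\C^N)$, where the coefficients are distributions and $A_{jk}+A_{kj}\in\El^\infty$. The expression estimated in (H2) equals $-\sum_{j,k}\int\partial_j\eta\,\partial_k\eta\,(A_{jk}+A_{kj})u\cdot\bar v$. If $\h$ is sectorial and closable, then the proof of (ii) shows that multiplication by $\eta$ is continuous in the form norm. The closure therefore satisfies (H2).
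\end{rem}

\subsection{A covariant Dorronsoro inequality}
Let $O$ and $\ba$ be as in (H3) and fix $j$. Almost every line parallel to the $j$th axis meets $O$ in a union of intervals on which $\ba_j$ is locally integrable. On each interval we solve $\partial_jU_j=i\ba_jU_j$, with $U_j=I$ at the point whose $j$th coordinate comes first in a fixed enumeration of $\mathbb Q$. We set $U_j:=I$ elsewhere. Then $U_j$ is unitary, the Picard series shows that it is measurable, and
\begin{equation}\label{eq:gauge}
\partial_j(U_j^*u)=U_j^*(\partial_j-i\ba_j)u\qquad\text{on }\R^n.
\end{equation}
This holds for $u\in C_c^\infty(O;\C^N)$, and hence for all $u\in\mathrm W^{1,2}_{\ba,0}(O)$.

\begin{lem}\label{lem:Dor}
For each cube $Q$ there is a subspace $\cP_Q\subseteq\El^2(Q;\C^N)$ of dimension at most $4N16^n$ such that, for all cubes $Q_0$ and all $u\in\mathrm W^{1,2}_{\ba,0}(O)$,
\[
\sum_{Q\in\cD(Q_0)}\ell(Q)^{-2}\dist_{\El^2(Q)}(u,\cP_Q)^2\leq9n\|\nabla_\ba u\|_2^2.
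\]
\end{lem}
\begin{proof}
First let $v\in\mathrm W^{1,2}(I)$ for an interval $I$. Let $v_k$ be its piecewise affine interpolant on the subintervals of length $\ell_k:=3^{-k}|I|$. The functions $\Delta_k:=v_{k+1}'-v_k'$ are the martingale differences of $v'$, and $\|v_{k+1}-v_k\|_I\leq\ell_k\|\Delta_k\|_I$. Hence $\ell_k^{-1}\|v-v_k\|_I\leq\sum_{i\geq0}3^{-i}\|\Delta_{k+i}\|_I$, and
\begin{equation}\label{eq:1D}
\sum\nolimits_{k\geq0}\ell_k^{-2}\|v-v_k\|_I^2\leq\tfrac94\|v'\|_I^2.
\end{equation}

Let $P_j$ be the orthogonal projection in $\El^2(Q)$ onto the functions that are affine in $x_j$. It acts in that variable with a kernel bounded by $4/\ell(Q)$. The operator $K:=(U_1P_1U_1^*)\cdots(U_nP_nU_n^*)$ therefore has a kernel on $Q\times Q$ bounded by $4^n/|Q|$, and its squared Hilbert--Schmidt norm is at most $N16^n$. So $K=K_0+K_1$, where $K_0$ has rank at most $4N16^n$ and $\|K_1\|\leq\frac12$. Set $\cP_Q:=(1-K_1)^{-1}\ran(K_0)$. Since $u-(1-K_1)^{-1}K_0u=(1-K_1)^{-1}(u-Ku)$ on $Q$, we have
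\[
\dist_{\El^2(Q)}(u,\cP_Q)\leq2\|u-Ku\|_Q\leq2\sum\nolimits_j\|(1-P_j)U_j^*u\|_Q.
\]
We conclude by applying~\eqref{eq:1D} to $U_j^*u$ on lines and using~\eqref{eq:gauge}.
\end{proof}

\section{Carleson embeddings for filtrations of finite rank}\label{sec:Car}
Let $\cD$ consist of the first finitely many generations of $\cD(Q_0)$, and let $\cC:=\{R\in\cD:3R\in\cD\}$ be the family of \emph{central} cubes. The letter $R$ always denotes a central cube, and $\sum_{Q'}$ denotes the sum over the children of $Q$ that belong to $\cD$. No constant in this section depends on $\cD$.

Suppose that we are given Hilbert spaces $\cG_Q$, for $Q\in\cD$, and linear \emph{restriction maps} from $\cG_Q$ to $\cG_{Q'}$ such that $\sum_{Q'}\|f\|_{\cG_{Q'}}^2\leq\|f\|_{\cG_Q}^2$. These maps and their compositions are suppressed in the notation.

\begin{definition}
A \emph{filtration} $\cH$ is a family of linear subspaces $\cH_Q\subseteq\cG_Q$ that is stable under restriction, together with non-negative quadratic forms $q_Q$ on $\cH_Q$, such that $\sum_{Q'}q_{Q'}\leq\frac19q_Q$ and $\cH_Q$ is complete for $\|y\|_{\cH_Q}^2:=\|y\|_{\cG_Q}^2+q_Q(y)$. We let $E_Q:\cG_Q\to\cH_Q$ be the adjoint of the inclusion.

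A family $\gamma$ of seminorms $\gamma_R$ on $\cH_R$ is \emph{Carleson on $\cH$} if
\[
\sum\nolimits_{R\subseteq Q}\gamma_R(y)^2\lesssim\|y\|_{\cH_Q}^2\qquad\text{for all }Q\in\cD\text{ and }y\in\cH_Q.
\]
The filtration has \emph{rank $d$} if there are subspaces $\cF_R\subseteq\cH_R$ of dimension at most $d$ such that the family $\pi_R:=\dist_{\cH_R}(\cdot,\cF_R)$ is Carleson on $\cH$.
\end{definition}

We regard $\cG$ as a filtration with $q=0$. A family that is Carleson on $\cG$ is Carleson on every filtration, and $q^{1/2}$ is always Carleson on $\cH$. The constants in the conclusions below depend only on $d$ and on the constants in the hypotheses.

\begin{lem}\label{lem:CH}
Let $T$ be an operator on a Hilbert space with $\|T\|\leq C$, let $\cF$ be a subspace of dimension at most $d$, and let $\gamma$ be a seminorm with $\dist(\cdot,\cF)\leq\gamma\leq C\|\cdot\|$. Then $\gamma(T^{d+1}z)\lesssim\max_{0\leq j\leq d}\gamma(T^jz)$ for all $z$.
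\end{lem}
\begin{proof}
Let $m$ be the maximum and let $\Pi$ be the orthogonal projection onto $\cF$. The identity
\[
T^{j+1}z-(\Pi T)^{j+1}\Pi z=(1-\Pi)T^{j+1}z+\Pi T\big(T^jz-(\Pi T)^j\Pi z\big)
\]
shows that $\|T^jz-(\Pi T)^j\Pi z\|\lesssim m$ for $j\leq d$. By the Cayley--Hamilton theorem, there is a monic polynomial $p$ of degree $d$, with roots of modulus at most $C$, such that $p(\Pi T)\Pi=0$. Thus $\|p(T)z\|\lesssim m$, so $\gamma(Tp(T)z)\lesssim m$, and the result follows.
\end{proof}

The next proof is a variational form of the Bellman function argument with a parameter in~\cite{CT}, where that idea is credited to Nazarov.

\begin{thm}\label{thm:embed}
If $\cH$ has rank $d$ and $\gamma$ is Carleson on $\cH$, then $\gamma\circ E$ is Carleson on $\cG$.
\end{thm}
\begin{proof}
Replacing $\gamma^2$ by $\gamma^2+\pi^2$, we may assume that $\gamma\geq\pi$. We also set $\gamma_Q:=0$ for $Q\notin\cC$. The operators $\Xi_Q\geq0$ on $\cH_Q$ defined by $\langle\Xi_Qy,y\rangle=\sum_{R\subseteq Q}\gamma_R(y)^2$ are uniformly bounded. Fix $Q_1\in\cD$, $f\in\cG_{Q_1}$ and $s\in\{1,\dots,d+1\}$. For $Q\subseteq Q_1$, the functional
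\[
\Phi_Q(y):=\|f-y\|_{\cG_Q}^2+q_Q(y)+s\langle\Xi_Qy,y\rangle
\]
on $\cH_Q$ attains its minimum at $y_{Q,s}:=(1+s\Xi_Q)^{-1}E_Qf$. Since $\Phi_Q(y)\geq s\gamma_Q(y)^2+\sum_{Q'}\Phi_{Q'}(y)$, we have $\min\Phi_Q\geq\gamma_Q(y_{Q,s})^2+\sum_{Q'}\min\Phi_{Q'}$. Iteration gives
\begin{equation}\label{eq:Bell}
\sum\nolimits_{R\subseteq Q_1}\gamma_R(y_{R,s})^2\leq\Phi_{Q_1}(0)=\|f\|_{\cG_{Q_1}}^2.
\end{equation}
Now let $z:=\prod_{s=1}^{d+1}(1+s\Xi_R)^{-1}E_Rf$. By partial fractions, each of $z,\Xi_Rz,\dots,\Xi_R^dz$ is a linear combination of the $y_{R,s}$. Also, $E_Rf$ is a linear combination of $z,\Xi_Rz,\dots,\Xi_R^{d+1}z$. All of the coefficients depend only on $d$. Lemma~\ref{lem:CH} gives $\gamma_R(E_Rf)\lesssim\max_s\gamma_R(y_{R,s})$, and we conclude by~\eqref{eq:Bell}.
\end{proof}

\begin{thm}\label{thm:transfer}
Let $\cH$ and $\cH'$ be filtrations of rank $d$ such that
\begin{equation}\label{eq:trans}
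\|y\|_{\cH_R}^2\lesssim\|E_R'y\|_{\cH'_R}^2+q_R(y)\qquad\text{for all }R\in\cC\text{ and }y\in\cH_R.
\end{equation}
Let $\beta_R\lesssim\|\cdot\|_{\cH_R}$ be seminorms on $\cH_R$. If $\beta\circ E$ is Carleson on $\cH'$, then $\beta$ is Carleson on $\cH$.
\end{thm}
\begin{proof}
Let $\mathsf q_R$ be the operator on $\cH_R$ that represents $q_R$. Then $0\leq\mathsf q_R\leq1$, so $\|\mathsf q_Ry\|_{\cH_R}^2\leq q_R(y)$. The operator $T_R:=E_RE_R'+\mathsf q_R$ on $\cH_R$ represents the right-hand side of~\eqref{eq:trans}, so $T_R$ and $T_R^{-1}$ are uniformly bounded.

Suppose that $\gamma_R\lesssim\|\cdot\|_{\cH_R}$ and that $\gamma\circ E$ is Carleson on $\cH'$. Theorem~\ref{thm:embed} for $\cH'$ shows that $\gamma\circ EE'$ is Carleson on $\cG$, so $\gamma\circ T$ is Carleson on $\cH$. Theorem~\ref{thm:embed} for $\cH$ then shows that $\gamma\circ T$ satisfies the assumptions made on $\gamma$. By induction, $\gamma\circ T^j$ is Carleson on $\cH$ for $1\leq j\leq d+1$.

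This applies to $\gamma:=(\beta^2+\pi^2)^{1/2}$, since $\pi\circ E$ is Carleson on $\cG$. Lemma~\ref{lem:CH}, applied to $T_R^{-1}$ and $z=T_R^{d+1}y$, gives $\gamma_R(y)\lesssim\max_{1\leq j\leq d+1}\gamma_R(T_R^jy)$. Hence $\gamma$ is Carleson on $\cH$.
\end{proof}

\section{Square function estimates and Theorem~\ref{thm:main}}\label{sec:main}
For use in Section~\ref{sec:BVP}, we replace (H3) by a weaker hypothesis. Define a seminorm on $\El^2$ by
\[
\nu_Q(u)^2:=\inf_{v\in\cV}\big(\ell(Q)^{-2}\|u-v\|_Q^2+\h_0(v)\big).
\]
\begin{enumerate}[label=(D)]
\item There are $d$, $C_D$ and, for each cube $Q$, a subspace $\cP_Q\subseteq\El^2$ of dimension at most $d$ such that $\delta_Q(u):=\inf_{p\in\cP_Q}\nu_Q(u-p)$ satisfies $\sum_{Q\in\cD(Q_0)}\delta_Q(u)^2\leq C_D\h_0(u)$ for all cubes $Q_0$ and all $u\in\cV$.
\end{enumerate}

\begin{thm}\label{thm:SF}
Suppose that \textup{(H1)}, \textup{(H2)} and \textup{(D)} hold. Let $G:\cV\to\El^2(\Omega;\C^{N'})$ be a linear map such that $\|Gv\|_2^2\leq\h_0(v)$, and $Gv=0$ on every cube on which $v=0$. If $\tau>0$ and $t_k:=3^k\tau$, then
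\[
\sum_{k\in\Z}t_k^{-2}\|u-u_{t_k}\|_2^2+\Big\|\sup_{k\in\Z}|Gu_{t_k}|\Big\|_2^2\lesssim\h_0(u)\qquad\text{for all }u\in\cV,
\]
with a constant that depends only on $n$, $M$, $\Lambda$, $d$ and $C_D$.
\end{thm}
\begin{proof}
Fix $u\in\cV$. It suffices to consider $k$ in a finite set $\mathcal K$. Choose disjoint measurable sets $Y_k$ such that $\max_{k\in\mathcal K}|Gu_{t_k}|=\sum_k1_{Y_k}|Gu_{t_k}|$. Set $t_Q:=\eps\ell(Q)$, where $\eps=\eps(n,M,\Lambda)\in(0,1)$ is specified in Step~5. Let $\cD$ be as in Section~\ref{sec:Car}, with $t_{Q_0}\in3^{\Z}\tau$. Define
\[
\gamma_R(v):=\|Gv\|_{Y_k\cap\frac13R}\quad\text{if $t_R=t_k$ for some $k\in\mathcal K$},
\]
and $\gamma_R:=0$ otherwise. Note that $\sum_R\gamma_R^2\leq\h_0$.

\step{1} We construct the spaces $\cG_Q$. Let $\sigma_Q(v):=\sup\{|\h(v,\phi)|:\phi\in\cV_Q,\ \h_0(\phi)\leq1\}$. The spaces $\cV_{Q'}$ are $\h_0$-orthogonal by Lemma~\ref{lem:Cacc}(i), so $\sum_{Q'}\sigma_{Q'}^2\leq\sigma_Q^2$. For a small constant $c=c(M,C_D)$, the quadratic forms
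\[
m_Q:=c\Big(\sigma_Q^2+\sum_{S\in\cD,\,S\subseteq Q}\delta_S^2+\sum_{R\subseteq Q}\gamma_R^2\Big)
\]
satisfy $\sum_{Q'}m_{Q'}\leq m_Q\leq\h_0$, and $m_Q(v)$ depends only on the restriction of $v$ to $Q$. Define
\begin{equation}\label{eq:energy}
\begin{split}
e_Q(v)&:=\h_0(v)-\inf_{w\in\cV_Q}(\h_0-m_Q)(v+w)\\
&\phantom{:}=\sup_{w\in\cV_Q}\big(m_Q(v+w)-\h_0(w)-2\Re\h_0(v,w)\big).
\end{split}
\end{equation}
The infimum is a squared distance to a subspace in a seminorm, so it is a non-negative quadratic form that vanishes on $\cV_Q$. Hence $e_Q$ is a quadratic form with
\begin{equation}\label{eq:eprop}
m_Q\leq e_Q\leq\h_0\quad\text{and}\quad e_Q(v,\phi)=\h_0(v,\phi)\quad\text{for all }v\in\cV,\ \phi\in\cV_Q.
\end{equation}
The second line of~\eqref{eq:energy} shows that $e_Q(v)$ depends only on the restriction of $v$ to $Q$. Taking $w=\sum_{Q'}w_{Q'}$ with $w_{Q'}\in\cV_{Q'}$ in that line gives $\sum_{Q'}e_{Q'}\leq e_Q$.

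Let $\cG_Q$ be the Hilbert space completion of $(\cV,e_Q)$ modulo null vectors, with restriction maps induced by the identity on $\cV$. By~\eqref{eq:eprop}, the seminorms that make up $m_Q$ extend continuously to $\cG_Q$. So do $\h(\cdot,\phi)$ and $\h_0(\cdot,\phi)$ for $\phi\in\cV_Q$, and these extensions are compatible with restriction. Moreover, $\gamma$ is Carleson on $\cG$.

\step{2} We construct two filtrations. Let $\g\in\{\h_0,\h\}$. Let $\cH_Q^\g$ consist of all $y\in\cG_Q$ for which there is $g_y\in\El^2(Q\cap\Omega)$, necessarily unique, with $\g(y,\phi)=\langle g_y,\phi\rangle$ for all $\phi\in\cV_Q$. With $q_Q^\g(y):=t_Q^2\|g_y\|_2^2$, this is a filtration, since $y\mapsto g_y$ is closed and commutes with restriction.

For $f\in\cG_Q$, the Lax--Milgram theorem provides a unique $w=w_Q^\g f\in\cV_Q$ such that
\begin{equation}\label{eq:local}
t_Q^{-2}\langle w,\phi\rangle+\g(w,\phi)=\g(f,\phi)\qquad\text{for all }\phi\in\cV_Q.
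\end{equation}
Set $K_Q^\g f:=f-w$ and $\theta_Q^\g(f):=t_Q^{-1}\|w\|_2$. Omitting the indices, we have $Kf\in\cH$ with $g_{Kf}=t^{-2}w$, so $q(Kf)=\theta(f)^2$. Testing~\eqref{eq:local} with $w$ gives
\begin{equation}\label{eq:basic}
\theta(f)+\|Kf\|_{\cH}\lesssim\|f\|_\cG\quad(f\in\cG_Q),\qquad\theta(y)^2+\|y-Ky\|_\cG^2\leq q(y)\quad(y\in\cH_Q).
\end{equation}
If $v\in\cV_Q$, then $t^{-2}\langle Kv,\phi\rangle+\g(Kv,\phi)=t^{-2}\langle v,\phi\rangle$. Testing with $Kv$ gives
\begin{equation}\label{eq:weak}
\theta(v)+\|Kv\|_\cG\leq3t^{-1}\|v\|_2\qquad(v\in\cV_Q).
\end{equation}
When $\g=\h_0$, we have $K=E$. Indeed, for $y\in\cH_Q$, it follows from~\eqref{eq:eprop} that
\[
\langle Kf,y\rangle_\cH=\langle f-w,y\rangle_\cG+\langle w,g_y\rangle=\langle f,y\rangle_\cG.
\]

\step{3} We show that $\cH^\g$ has rank $d$. Let $R\in\cC$, $S:=3R$, $\ell:=\ell(S)$ and
\[
\omega_S(v):=\sup\{|\g(v,\phi)|:\phi\in\cV_S,\ \h_0(\phi)+\ell^{-2}\|\phi\|_2^2\leq1\}.
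\]
Choose $\eta\in C_c^\infty(S;[0,1])$ with $\eta=1$ on $R$ and $|\nabla\eta|\lesssim\ell^{-1}$. For $v\in\cV$, items (iii) and (ii) of Lemma~\ref{lem:Cacc} give
\[
\h_0(\eta v)\lesssim\omega_S(v)\big(\h_0(\eta v)^{1/2}+\ell^{-1}\|v\|_S\big)+\ell^{-2}\|v\|_S^2.
\]
Since $e_R(v)=e_R(\eta v)\leq\h_0(\eta v)$, we obtain $\|v\|_{\cG_R}\lesssim\ell^{-1}\|v\|_S+\omega_S(v)$. We apply this to $v-v'$ for arbitrary $v'\in\cV$, and use $\|v'\|_{\cG_R}+\omega_S(v')\lesssim\h_0(v')^{1/2}$, to get
\[
\|v\|_{\cG_R}\lesssim\nu_S(v)+\omega_S(v).
\]
Let $Z_1$ and $Z_2$ be the Hilbert space completions of $(\El^2,\nu_S)$ and $(\cV,\omega_S)$ modulo null vectors. The last estimate shows that $(v,v)\mapsto v$ extends to a uniformly bounded operator $X:Z_1\oplus Z_2\to\cG_R$. With $\cF_R':=X(\cP_S\oplus\{0\})$, we have
\[
\dist_{\cG_R}(v,\cF_R')\lesssim\delta_S(v)+\omega_S(v).
\]
This extends by continuity to $v\in\cG_S$. If $y\in\cH_S$, then $\omega_S(y)\lesssim q_S(y)^{1/2}$ and $y=E_Ry+\mathsf q_Ry$ in $\cH_R$. Hence $\cF_R:=E_R\cF_R'$ satisfies
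\[
\dist_{\cH_R}(y,\cF_R)^2\lesssim\delta_S(y)^2+q_S(y).
\]
For $y\in\cH_Q$, the sum over $R\subsetneq Q$ is at most a multiple of $m_Q(y)+q_Q(y)$, because $3R\subseteq Q$ for these cubes. The term $R=Q$, if present, is at most $\|y\|_{\cH_Q}^2$.

\step{4} From now on, $\cH,E,q$ refer to $\h_0$, and $\cH',E',q'$ refer to $\h$. We claim that
\[
\beta_R(f)^2:=\theta_R^\h(f)^2+\gamma_R(K_R^\h f)^2
\]
defines a Carleson family on $\cG$. We first verify~\eqref{eq:trans}. If $y\in\cH_R$, then~\eqref{eq:eprop} and~\eqref{eq:basic} give
\[
\|y\|_{\cG_R}^2=\langle E_R'y,K_R^\h y\rangle_{\cH_R'}+\h_0(y,w_R^\h y)\lesssim\big(\|E_R'y\|_{\cH_R'}+q_R(y)^{1/2}\big)\|y\|_{\cG_R},
\]
as required. By~\eqref{eq:basic}, we have $\beta_R\lesssim\|\cdot\|_{\cG_R}$, and $\beta_R^2\lesssim\gamma_R^2+q_R'$ on $\cH_R'$. Thus $\beta$ is Carleson on $\cH'$. Next, $f-E_Rf=w_R^{\h_0}f\in\cV_R$, so~\eqref{eq:weak} gives
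\[
\beta_R(f-E_Rf)\lesssim\theta_R^{\h_0}(f)=q_R(E_Rf)^{1/2}.
\]
By Theorem~\ref{thm:embed}, the family $\beta\circ(1-E)$ is therefore Carleson on $\cG$. It follows that $\beta\circ E$ is Carleson on $\cH'$. Theorem~\ref{thm:transfer} now shows that $\beta$ is Carleson on $\cH$, and Theorem~\ref{thm:embed} shows that $\beta\circ E$ is Carleson on $\cG$. This proves the claim. In particular,
\begin{equation}\label{eq:beta}
\sum\nolimits_{R\in\cC}\beta_R(u)^2\lesssim e_{Q_0}(u)\leq\h_0(u).
\end{equation}

\step{5} We compare the local and global resolvents. Let $t=t_R=t_k$ with $k\in\mathcal K$, and set $z:=u-u_t-w_R^\h u\in\cV$. Since $u-u_t$ satisfies~\eqref{eq:local} with $\g=\h$ and $f=u$, we have $\h(z,\phi)=-t^{-2}\langle z,\phi\rangle$ for all $\phi\in\cV_R$. Choose $\eta\in C_c^\infty(R;[0,1])$ with $\eta=1$ on $\frac13R$ and $|\nabla\eta|\leq C(n)/\ell(R)$. Lemma~\ref{lem:Cacc}(iii) gives
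\[
\|Gz\|_{\frac13R}^2+t^{-2}\|z\|_{\frac13R}^2\leq\h_0(\eta z)+2t^{-2}\|\eta z\|_2^2\leq C_1\eps^2t^{-2}\|z\|_R^2,
\]
where $C_1=C_1(n,M,\Lambda)$. We choose $\eps$ so that $4C_1\eps^2\leq\frac123^{-n}$. The functions $W_k:=t_k^{-2}|u-u_{t_k}|^2+1_{Y_k}|Gu_{t_k}|^2$ then satisfy
\[
\int_{\frac13R}W_k\leq C\beta_R(u)^2+\tfrac123^{-n}\int_RW_k.
\]
We sum over $R$ using~\eqref{eq:beta}. We then let $Q_0$ increase to $\R^n$ by tripling it about its centre $x_0$, keeping enough generations to include every $k\in\mathcal K$. The central cubes of sidelength $\ell$ become those centred on $x_0+3\ell\Z^n$. They fill a proportion $3^{-n}$ of $\R^n$, and their middle thirds fill a proportion $9^{-n}$. Averaging $x_0$ over a common period gives
\[
9^{-n}\sum_{k\in\mathcal K}\int W_k\leq C\h_0(u)+\tfrac129^{-n}\sum_{k\in\mathcal K}\int W_k.
\]
The last term is finite and can be absorbed.
\end{proof}

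\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\nu_Q(u)\leq\ell(Q)^{-1}\|u\|_{Q\cap\Omega}$, Lemma~\ref{lem:Dor} applied to $\tilde u$ shows that (H3) implies (D). We apply Theorem~\ref{thm:SF} with $G=0$ and integrate over $\tau\in[1,3]$ against $\mathrm d\tau/\tau$. This gives $\cI_L\lesssim\h_0$ on $\cV$. The same holds for $L^*$, so Lemma~\ref{lem:crit} applies.
\end{proof}

\section{Schr\"odinger operators and Theorem~\ref{thm:Schr}}\label{sec:Schr}
\subsection{An estimate for matrices}
The theorem rests on an estimate that is uniform in the size of a matrix. Its proof uses positive supersolutions to write a form bounded potential as a divergence plus a remainder, as Jaye--Maz'ya--Verbitsky~\cite{JMV} do with positive solutions. Here the supersolutions are adapted to the function being estimated.

\begin{prop}\label{prop:matrix}
Let $H$ be a real symmetric positive definite matrix with $H_{xy}\leq0$ for $x\neq y$, and let $U$ be a real diagonal matrix with $\pm U\leq MH$. Then $L:=H+iU$ satisfies
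\[
X:=\int_0^\infty\|Le^{-tL}f\|^2\dd t\leq C(1+M)^4\langle Hf,f\rangle
\]
for all vectors $f$, where $C$ is an absolute constant.
\end{prop}
\begin{proof}
We may assume that $Y:=\langle Hf,f\rangle>0$. Implicit constants in this proof are absolute.

\step{1} The matrices $H_\pm:=H\pm U/(2M)$ lie between $\frac12H$ and $\frac32H$, and they have non-positive off-diagonal entries. The minimiser of $\langle H_\pm v,v\rangle$ over $v\geq|f|$ satisfies $H_\pm v\geq0$ and $\langle H_\pm v,v\rangle\leq\frac32\langle H|f|,|f|\rangle\leq\frac32Y$. Adding a small multiple of the positive vector $H_\pm^{-1}1$, we obtain $\rho_\pm$ with
\[
\rho_\pm>|f|,\qquad H_\pm\rho_\pm>0,\qquad\langle H_\pm\rho_\pm,\rho_\pm\rangle\leq2Y.
\]
Write $\rho_\pm=\rho e^{\pm\psi}$. Set $m:=\rho^2$ and $\kappa:=\rho\,(H\rho)$. For $x\neq y$, set $c_{xy}:=-H_{xy}\rho_x\rho_y\geq0$, and let $c_{xx}:=0$. The operator $\mathsf H:=\rho^{-1}H\rho$ is self-adjoint on $\ell^2(m)$, and
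\begin{equation}\label{eq:Doob}
m_x(\mathsf Hv)_x=\kappa_xv_x+\sum\nolimits_yc_{xy}(v_x-v_y),\qquad\langle\mathsf Hv,v\rangle_m=\sum\nolimits_x\mathcal E_x(v),
\end{equation}
where $\mathcal E_x(v):=\kappa_x|v_x|^2+\frac12\sum_yc_{xy}|v_x-v_y|^2$. Let $\nu^\pm:=\rho_\mp\,(H_\pm\rho_\pm)>0$ and $\psi_{xy}:=\psi_y-\psi_x$. Applying~\eqref{eq:Doob} to $v=e^{\pm\psi}$ gives
\[
\kappa_x=\frac{\nu_x^++\nu_x^-}2+\sum_yc_{xy}(\cosh\psi_{xy}-1),\qquad
\frac{m_xU_x}{2M}=\frac{\nu_x^+-\nu_x^-}2+\sum_yc_{xy}\sinh\psi_{xy}.
\]
In particular, $\kappa>0$. The antisymmetric matrix $s_{xy}:=\tanh(\psi_{xy}/2)$ satisfies $\sinh\psi_{xy}=(\cosh\psi_{xy}+1)s_{xy}$ and $2s_{xy}^2\leq\cosh\psi_{xy}-1$. Therefore,
\begin{equation}\label{eq:div}
\frac{m_xU_x}{2M}=r_x+2\sum_yc_{xy}s_{xy},\qquad|r_x|\leq\kappa_x,\qquad2\sum_yc_{xy}s_{xy}^2\leq\kappa_x.
\end{equation}

We also have $\sum_x\kappa_x\lesssim Y$. Indeed, $\sum_x\nu_x^\pm=\langle H_\pm\rho_\pm,\rho_\mp\rangle\lesssim Y$. The second identity in~\eqref{eq:Doob}, with $(H_\pm,\rho_\pm)$ in place of $(H,\rho)$ and $v=\rho_\mp/\rho_\pm$, gives
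\[
2\sum\nolimits_{x,y}c_{xy}e^{\mp(\psi_x+\psi_y)}\sinh^2\psi_{xy}\leq\langle H_\pm\rho_\mp,\rho_\mp\rangle\lesssim Y.
\]
It remains to add these two inequalities and use $\cosh-1\leq\sinh^2$.

\step{2} Let $P_t:=e^{-t\mathsf H}$, $u(t):=\rho^{-1}e^{-tL}f$ and $a(t):=P_t(\kappa/m)=\mathsf HP_t1>0$. The Lie product formula gives $|e^{-t(\mathsf H+iU)}v|\leq P_t|v|$, so $|u(t)|\leq P_t1\leq1$. Also,
\[
\sum\nolimits_x\mathcal E_x(u(0))=Y,\qquad\int_0^\infty\|a\|_m^2\dd t=\tfrac12\sum\nolimits_x\kappa_x\lesssim Y,\qquad\int_0^\infty\|\dot u\|_m^2\dd t=X<\infty.
\]
The Cauchy--Schwarz inequality gives $|\dot u(2t)|^2\leq(P_t|\dot u(t)|)^2\leq a(2t)P_t\big(|\dot u(t)|^2/a(t)\big)$. Since $\sum_x\kappa_x(P_tv)_x=\langle v,a(t)\rangle_m$, we obtain
\begin{equation}\label{eq:A}
\int_0^\infty\sum_x\frac{\kappa_x|\dot u_x|^2}{a_x}\dd t\leq2X.
\end{equation}
Next, \eqref{eq:Doob} shows that $\mathcal E_x(u)\leq-m_x\big((\partial_t+\mathsf H)|u|^2\big)_x$, since $U$ is real. As $\mathsf Ha=-\dot a$, it follows that $\sum_xa_x\mathcal E_x(u)\leq\partial_t\langle a,|u|^2\rangle_m-2\langle a,\partial_t|u|^2\rangle_m$. We integrate and use $|u|\leq1$ to get
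\begin{equation}\label{eq:B}
\int_0^\infty\sum_xa_x\mathcal E_x(u)\dd t\leq4\int_0^\infty\langle a,|\dot u|\rangle_m\dd t\lesssim X^{1/2}Y^{1/2}.
\end{equation}

\step{3} Let $\alpha_x:=\Im\int_0^\infty u_x\overline{\dot u_x}\dd t$. We pair $\dot u=-(\mathsf H+iU)u$ with $\dot u$, take real parts and use~\eqref{eq:div} to obtain
\[
X=\tfrac12Y+\sum_xm_xU_x\alpha_x=\tfrac12Y+2M\Big(\sum_xr_x\alpha_x+\sum_{x,y}c_{xy}s_{xy}(\alpha_x-\alpha_y)\Big).
\]
Integration by parts in $t$ gives
\[
\alpha_x-\alpha_y=\Im\int_0^\infty(u_x-u_y)\overline{(\dot u_x+\dot u_y)}\dd t-\Im\Big(u_y(0)\overline{(u_x(0)-u_y(0))}\Big).
\]
By~\eqref{eq:div}, both $|r_x||u_x|$ and $\sum_yc_{xy}|s_{xy}||u_x-u_y|$ are at most $(\kappa_x\mathcal E_x(u))^{1/2}$. Hence
\begin{align*}
X&\lesssim Y+M\sum_x\big(\kappa_x\mathcal E_x(u(0))\big)^{1/2}+M\int_0^\infty\sum_x|\dot u_x|\big(\kappa_x\mathcal E_x(u)\big)^{1/2}\dd t\\
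&\lesssim(1+M)Y+MX^{3/4}Y^{1/4},
\end{align*}
by~\eqref{eq:A}, \eqref{eq:B} and the Cauchy--Schwarz inequality. The result follows.
\end{proof}

\subsection{Approximation}
\begin{proof}[Proof of Theorem~\ref{thm:Schr}]
The adjoint form has potential $\overline V$. By Lemma~\ref{lem:crit}, it thus suffices to prove $\cI_L(f)\leq C(M)\h_0(f)$ for $f\in C_c^\infty(\Omega)$.

\step{1} Suppose that $V$ is a bounded function. Then $L=H+iU$, where $U:=\Im V$, and $H:=-\Delta+\Re V$ has positivity preserving resolvents. By~\eqref{eq:lsc}, we may add a small constant and assume that $H$ is invertible. The bounded operators $H_\delta:=\delta^{-1}(1-(1+\delta H)^{-1})\leq H$ satisfy $H_\delta^{-1}=H^{-1}+\delta$. Therefore $H_\delta^{-1/2}UH_\delta^{-1/2}\to H^{-1/2}UH^{-1/2}$ in norm, and $\pm U\leq2MH_\delta$ for small $\delta>0$.

Choose orthogonal projections $\Pi_j\to1$ strongly, each onto the span of finitely many indicators of disjoint sets. In the basis of normalised indicators, $\Pi_jH_\delta\Pi_j$ and $\Pi_jU\Pi_j$ satisfy the hypotheses of Proposition~\ref{prop:matrix} with constant $2M$. By~\eqref{eq:QE}, the required bound holds for $\Pi_j(H_\delta+iU)\Pi_j$ and $\Pi_jf$. We let $j\to\infty$ and then $\delta\to0$. The operators are accretive, and $H_\delta v\to Hv$ for $v\in\dom(H)$, so the resolvents converge strongly in both limits. We conclude by~\eqref{eq:lsc}.

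\step{2} In general, let $\Omega_k:=\{x\in\Omega:|x|<k,\ \dist(x,\R^n\setminus\Omega)>2/k\}$. Let $\varphi_k\geq0$ be a mollifier supported in $B(0,1/k)$, and let $\tau_y$ denote translation by $y$. The form
\[
\h^k(u,v):=\int\varphi_k(y)\h(\tau_yu,\tau_yv)\dd y\qquad(u,v\in C_c^\infty(\Omega_k))
\]
is sectorial with constant $M$, and it is the form of $-\Delta+V_k$ with $V_k$ bounded on $\Omega_k$. Step~1 applies to the associated operator $L_k$. For $\phi\in C_c^\infty(\Omega_k)$, convexity and the Cauchy--Schwarz inequality give
\[
\h_0(\varphi_k*u)\leq\h_0^k(u),\qquad|\h^k(u,\phi)-\h(\varphi_k*u,\phi)|\lesssim\h_0^k(u)^{1/2}\sup_{|y|\leq1/k}\h_0(\tau_y\phi-\phi)^{1/2}.
\]
Both estimates extend to $u\in\mathrm W_0^{1,2}(\Omega_k)$.

Fix $t>0$ and let $u^k:=(1+t^2L_k)^{-1}f$ for large $k$. Then $\|u^k\|_2^2+t^2\h_0^k(u^k)\leq\|f\|_2^2$, so $\varphi_k*u^k$ is bounded in $\cV$. Also, $u^k-\varphi_k*u^k\to0$ weakly in $\El^2$. Every weak limit point $u$ of $(u^k)$ therefore lies in $\cV$ and satisfies $\langle u,\phi\rangle+t^2\h(u,\phi)=\langle f,\phi\rangle$ for all $\phi\in C_c^\infty(\Omega)$. Hence $u^k\to(1+t^2L)^{-1}f$ weakly. Since $\h_0^k(f)\to\h_0(f)$, we conclude by~\eqref{eq:lsc}.
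\end{proof}

\section{The Landau Hamiltonian and Theorem~\ref{thm:counter}}\label{sec:counter}
We place matrices of the type used by McIntosh~\cite{Mc} in the lowest Landau level.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Fix an integer $k\geq1$ for the first three steps.

\step{1} There are a strictly accretive matrix $S$, sectorial with $M=\frac13$, and a vector $\xi$ such that $\cI_S(\xi)>k\Re\langle S\xi,\xi\rangle$. Suppose otherwise. Let $Z$ be diagonal with entries $z_j>0$, let $\|X\|\leq1$, and set $S(\zeta):=Z(1+\zeta X)Z$ for $|\zeta|\leq\frac14$. By~\eqref{eq:QE}, the holomorphic function $S(\zeta)^{1/2}Z^{-1}$ is bounded independently of $X$, $Z$ and their size. So is its derivative at $0$, which has entries $X_{jl}z_j/(z_j+z_l)$. Taking $z_j=s^j$ and letting $s\to\infty$, we find that triangular truncation is bounded independently of the size. This is false (see~\cite[Chapter~4]{Dav}).

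\step{2} Let $H:=-(\nabla-i\ba)^2-2$ on $\R^2\cong\C$, with $\ba(x)=(-x_2,x_1)$. Its spectrum is $\{0,4,8,\dots\}$, and its kernel $\mathcal L$ consists of the square integrable functions $F(x)e^{-|x|^2/2}$ with $F$ entire. Let $P$ be the orthogonal projection onto $\mathcal L$.

The operators $PWP$, for $W\in C_c^\infty(\R^2)$, are norm dense in the compact operators on $\mathcal L$ (see~\cite{BC}). Indeed, if a trace class operator annihilates them, then its integral kernel vanishes on the diagonal. Up to Gaussian factors, that kernel is holomorphic in one variable and antiholomorphic in the other, so it is zero.

We regard $S$ as acting on a finite-dimensional subspace of $\mathcal L$ and extend it by the identity. By density and~\eqref{eq:lsc}, there is $W$ such that $T:=P(1+W)P$ is strictly accretive on $\mathcal L$, is sectorial with $M=\frac12$, and satisfies $\cI_T(\xi)>k\Re\langle T\xi,\xi\rangle$.

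Let $L_\tau:=\tau H+1+W$. For $u$ in its domain, write $u_0:=Pu$ and $u_1:=u-u_0$. Then
\[
\langle L_\tau u,u\rangle=\langle Tu_0,u_0\rangle+\tau\langle Hu_1,u_1\rangle+O(\|u_1\|_2\|u\|_2).
\]
Because of the spectral gap, the error is $O(\tau^{-1/2})$ times the real part of the first two terms. For large $\tau$, the operator $L_\tau$ is therefore strictly accretive and sectorial with $M=1$. If $u=(1+t^2L_\tau)^{-1}\xi$, then the same estimate shows that $u_1\to0$ as $\tau\to\infty$, while $(1+t^2T)u_0=\xi-t^2PWu_1$. Thus $u\to(1+t^2T)^{-1}\xi$. By~\eqref{eq:lsc}, we have $\cI_{L_\tau}(\xi)>k\Re\langle L_\tau\xi,\xi\rangle$ for some large $\tau$.

This inequality is unchanged if $L_\tau$ is replaced by $L_k:=\tau^{-1}L_\tau$. Approximating $\xi$ in the form norm, and using~\eqref{eq:lsc} again, we obtain $f_k\in C_c^\infty(\R^2)$ with
\[
\cI_{L_k}(f_k)>k\Re\langle L_kf_k,f_k\rangle>0.
\]

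\step{3} Let $B_k$ be a disc of large radius $s$, centred at the origin, that contains the support of $f_k$. Let $L$ be any maximal accretive realisation of a differential operator whose coefficients agree with those of $L_k$ on $B_k$. The function $z:=(1+t^2L)^{-1}f_k-(1+t^2L_k)^{-1}f_k$ solves $(1+t^2L_k)z=0$ in $B_k$, and it is smooth there. Lemma~\ref{lem:Cacc}(iii) gives $\|z\|_{\frac12B_k}\lesssim(t/s)\|f_k\|_2$. By monotone convergence, $\cI_{L_k}(f_k)$ is the supremum of its truncations to compact subsets of $(0,\infty)\times\R^2$. We can therefore fix $s$ so that
\begin{equation}\label{eq:bad}
\cI_L(f_k)>k\Re\langle L_kf_k,f_k\rangle\qquad\text{for every such }L.
\end{equation}

\step{4} Property~\eqref{eq:bad} is invariant under translations and dilations, where we normalise the principal part to remain $-\Delta$. We may thus assume that $\|f_k\|_2^2\leq\Re\langle L_kf_k,f_k\rangle$, and that the discs $2B_k$ are disjoint and form a locally finite family. Choose smooth real functions with $\sum_{k\geq0}\chi_k^2=1$, where $\chi_k\in C_c^\infty(2B_k)$ equals $1$ on $B_k$ for $k\geq1$. With $L_0:=-\Delta$, the operator $\sum_{k\geq0}\chi_kL_k\chi_k$ is sectorial on $C_c^\infty(\R^2)$ with $M=1$. It has the form stated in the theorem, since $\sum_k\chi_k\nabla\chi_k=0$.

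Let $L$ be its Friedrichs extension. If $\cV\subseteq\dom(L^{1/2})$, then the closed graph theorem and~\eqref{eq:QE} give $\cI_L(f_k)\lesssim\Re\langle L_kf_k,f_k\rangle$ uniformly in $k$. This contradicts~\eqref{eq:bad}.
\end{proof}

\section{The Regularity and Neumann problems and Theorem~\ref{thm:BVP}}\label{sec:BVP}
\subsection{Estimates for $DB$}
We also write $\nabla_\mu$ for the closure in $\El^2$ of its restriction to $C_c^\infty(\R^n;\C^N)$. It is injective, and a cut-off argument shows that its domain is $\dot\cV^{1,2}\cap\El^2$. As in~\cite{MT,DM}, we consider the self-adjoint operator
\[
D:=-\begin{bmatrix}0&\nabla_\mu^*\\ \nabla_\mu&0\end{bmatrix},\qquad\cX:=\overline{\ran(D)}=\El^2\oplus\nabla_\mu\dot\cV^{1,2}.
\]
Let $B$ be a bounded multiplication operator that is strictly accretive on $\cX$. We use the following facts, which hold for any self-adjoint $D$ (see~\cite{AAM1} and~\cite[Section~3 and Appendix~A]{MT}). The operators $DB$ and $BD$ are bisectorial, and $B:\cX\to\overline{\ran(BD)}$ is an isomorphism that intertwines them. If the estimate
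\begin{equation}\label{eq:DB}
\int_0^\infty\|\varphi(tDB)f\|_2^2\frac{\dd t}t\lesssim\|f\|_2^2\quad(f\in\cX),\qquad\varphi(z):=\frac z{1+z^2},
\end{equation}
holds for both $B$ and $B^*$, then duality gives the reverse estimate, and $DB$ has a bounded $\mathrm H^\infty$-calculus on $\cX$. We write $[z]:=\sqrt{z^2}$.

\begin{thm}\label{thm:DB}
The operator $DB$ has a bounded $\mathrm H^\infty$-calculus on $\cX$. If $f\in\cX$, $F(t):=e^{-t[DB]}f$ and $r\in[1,2)$, then $\|\mathcal N_rF\|_2\eqsim\|f\|_2$, and $F$ converges to $f$ almost everywhere for $\El^r$-Whitney averages. The constants depend only on $n$, $N$, $r$ and the upper and lower bounds for $B$.
\end{thm}
\begin{proof}
The form $\h(w,w'):=\langle BDw,Dw'\rangle$ on $\dom(D)$ satisfies (H1), and $L=DBD$. It satisfies (H2) because the expression there equals $-2\langle B[D,\eta]w,[D,\eta]w'\rangle$.

\step{1} We verify (D). For $w=(v,\Phi)$, we have $\h_0(w)\eqsim\|\nabla_\mu v\|_2^2+\|g\|_2^2$, where $g:=\nabla_\mu^*\Phi$. Lemma~\ref{lem:Dor} takes care of $v$, with spaces $\cP_Q$.

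Let $\ell:=\ell(Q)$. If $\psi\in\dom(\nabla_\mu)$ and $\nabla_\mu\psi=0$ outside $Q$, then~\eqref{eq:gauge} shows that $\psi=0$ outside $Q$ and $\|\psi\|_2\leq\ell\|\nabla_\mu\psi\|_2$. By the Riesz representation theorem, there is a space $\cP_Q'$ of square integrable vector fields on $Q$, with $\dim\cP_Q'\leq\dim\cP_Q$, such that $\nabla_\mu\psi\perp\cP_Q'$ implies $\psi\perp\cP_Q$ for all such $\psi$. We must estimate the distance $\delta_Q'$ in $\El^2(Q)\oplus\El^2(\R^n)$ from $(\ell^{-1}1_Q\Phi,0)$ to
\[
\{(\ell^{-1}1_Q\Phi'+p,\nabla_\mu^*\Phi'):\Phi'\in\dom(\nabla_\mu^*),\ p\in\cP_Q'\}.
\]
A unit vector orthogonal to this space has the form $(-\ell\nabla_\mu\psi,\psi)$, where $\psi$ is as above and $\psi\perp\cP_Q$. With $g_\ell:=(1+\ell^2\nabla_\mu^*\nabla_\mu)^{-1}g$, it follows that
\[
\delta_Q'=\sup_\psi|\langle g,\psi\rangle|=\sup_\psi|\langle g_\ell,\psi\rangle+\ell^2\langle\nabla_\mu g_\ell,\nabla_\mu\psi\rangle|\leq\dist_{\El^2(Q)}(g_\ell,\cP_Q)+\ell\|\nabla_\mu g_\ell\|_Q.
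\]
By Lemma~\ref{lem:Dor}, the sum of $(\delta_Q')^2$ over one generation is at most a multiple of $\ell^2\|\nabla_\mu g_\ell\|_2^2$. By the spectral theorem, the sum over all generations is at most a multiple of $\|g\|_2^2$. This proves (D).

\step{2} Let $f=Dw$, $w_t:=(1+t^2L)^{-1}w$ and $f_t:=Dw_t$, so $DBf_t=t^{-2}(w-w_t)$. If $\psi$ is $\varphi$ or $e^{-[z]}$, then $\psi(sBD)sBD$ is uniformly bounded for $s>0$. Hence
\[
\|\psi(sDB)(f-f_t)\|_2\lesssim\|\psi(sBD)BD(w-w_t)\|_2\lesssim s^{-1}\|w-w_t\|_2.
\]
Also, $\|\varphi(sDB)f_t\|_2\lesssim s\|DBf_t\|_2$. Thus $\|\varphi(tDB)f\|_2\lesssim t^{-1}\|w-w_t\|_2$, and~\eqref{eq:DB} follows from Theorem~\ref{thm:SF} and density. The same argument applies to $B^*$, so the calculus is bounded.

\step{3} The calculus gives $\|(e^{-s[DB]}-1)f_t\|_2\lesssim s\|DBf_t\|_2$. With Step~2, this yields $\|F(s)-f_t\|_2\lesssim t^{-1}\|w-w_t\|_2$ for $s\in[t,3t]$. Theorem~\ref{thm:SF}, with $G$ a multiple of $D$, shows that
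\[
F^*:=\sup_k|f_{t_k}|+\Big(\sum_k\int_{t_k}^{3t_k}|F(s)-f_{t_k}|^2\frac{\dd s}s\Big)^{1/2}
\]
satisfies $\|F^*\|_2\lesssim\|f\|_2$. The function $(\mathcal N_rF)^r$ is at most a multiple of the Hardy--Littlewood maximal function of $(F^*)^r$. As $r<2$, we obtain $\|\mathcal N_rF\|_2\lesssim\|f\|_2$, and this extends to $f\in\cX$ by Fatou's lemma.

If $f\in\dom(DB)\cap\cX$, then $\int_0^1\|F(s)-f\|_2^2\,\mathrm ds/s<\infty$. The maximal theorem and Lebesgue's differentiation theorem then give almost everywhere convergence of the Whitney averages. The bound for $\mathcal N_r$ extends this to all $f\in\cX$. Finally, the convergence implies that $|f|\leq\mathcal N_rF$ almost everywhere.
\end{proof}

\subsection{Well-posedness}
With Theorem~\ref{thm:DB} available, we follow the first-order method of Auscher--Axelsson--McIntosh~\cite{AAM2}.

\begin{proof}[Proof of Theorem~\ref{thm:BVP}]
Define $\overline\cA\xi:=((\cA\xi)_\perp,\xi_\parallel)$ and $\underline\cA\xi:=(\xi_\perp,(\cA\xi)_\parallel)$. By~\eqref{eq:ell}, the block $\cA_{\perp\perp}$ is pointwise strictly accretive, so $\overline\cA$ has a bounded inverse and is an automorphism of $\cX$. The matrix $B:=\underline\cA\,\overline\cA^{-1}$ is strictly accretive on $\cX$, since $\Re\langle\underline\cA\xi,\overline\cA\xi\rangle=\Re\langle\cA\xi,\xi\rangle$. Let $\chi^\pm$ be the spectral projections of $DB$ on $\cX$ for the right and left half-planes. They are bounded by Theorem~\ref{thm:DB}, and we set $\cX^+:=\chi^+\cX$.

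\step{1} We claim that $u\mapsto F:=\overline\cA\nabla_{t,\mu}u=(\partial_\nu u,\nabla_\mu u)$ is a bijection from the admissible solutions onto $\{e^{-t[DB]}f:f\in\cX^+\}$. Given such an $F$, define $u(t)\in\dot\cV^{1,2}$ by $\nabla_\mu u=F_\parallel$. The equation $\partial_tF+DBF=0$ reads
\begin{equation}\label{eq:CR}
\partial_tF_\parallel=\nabla_\mu(BF)_\perp,\qquad\partial_tF_\perp=\nabla_\mu^*(BF)_\parallel.
\end{equation}
The first identity gives $\partial_tu=(BF)_\perp$, so $F=\overline\cA\nabla_{t,\mu}u$. The second shows that $u$ is a solution.

Conversely, let $u$ be admissible. We first replace it by a mollification in $t$ with a kernel that uses only later times. Then $F$ is smooth with values in $\cX$, and $\partial_tu\in\dot\cV^{1,2}\cap\El^2$. Testing the equation with product functions gives~\eqref{eq:CR}. Hence, for $0<s<t$,
\[
\chi^+F(t)=e^{-(t-s)[DB]}\chi^+F(s),\qquad\chi^-F(s)=e^{-(t-s)[DB]}\chi^-F(t).
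\]
We let $t\to\infty$ along a sequence on which $F(t)$ is bounded. The adjoint semigroup on $\cX$ tends strongly to zero, so $\chi^-F=0$. Removing the mollification, we get $F(s)\in\cX^+$ and $F(t)=e^{-(t-s)[DB]}F(s)$ at all Lebesgue points $s<t$. Finally, we let $s\to0$ along Lebesgue points for which $F(s)$ converges weakly to some $f\in\cX^+$. This gives $F(t)=e^{-t[DB]}f$ and proves the claim.

By Theorem~\ref{thm:DB}, it remains to show that $f\mapsto f_\perp$ and $f\mapsto f_\parallel$ are isomorphisms from $\cX^+$ onto $\El^2$ and $\nabla_\mu\dot\cV^{1,2}$, with uniform bounds. Let $Jf:=(f_\perp,-f_\parallel)$, so $JD=-DJ$.

\step{2} If $\cA$ is block, then $JB=BJ$, so $J\chi^+=\chi^-J$. The two maps therefore have the inverses $h\mapsto2\chi^+(h,0)$ and $h\mapsto2\chi^+(0,h)$.

\step{3} If $\cA$ is Hermitian, then $JB$ is self-adjoint, because $\langle J\underline\cA\xi,\overline\cA\xi\rangle=2\Re\langle\xi_\perp,(\cA\xi)_\perp\rangle-\langle\cA\xi,\xi\rangle$ is real. For $f\in\cX^+$, we obtain
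\[
\partial_t\langle JBF,F\rangle=-2\Re\langle JBF,DBF\rangle=0.
\]
Since $F(t)\to0$ as $t\to\infty$, we have $\langle JBf,f\rangle=0$. This gives the Rellich identities $\langle Bf,f\rangle=2\langle(Bf)_\perp,f_\perp\rangle=2\langle(Bf)_\parallel,f_\parallel\rangle$, whence $\|f\|_2\eqsim\|f_\perp\|_2\eqsim\|f_\parallel\|_2$.

These bounds are uniform along the path $(1-s)I+s\cA$ for $s\in[0,1]$. The projection $\chi^+$ is a strong limit of Cauchy integrals of resolvents, which are bounded locally uniformly in $B$. It therefore depends holomorphically, and so continuously in norm, on $B$ (see~\cite[Section~6]{AKM}). Surjectivity follows from Step~2 at $s=0$ and the method of continuity.
\end{proof}

\end{document}
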